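\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\dfn}[1]{\textbf{#1}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\mcb}{\mathcal{B}}
\newcommand{\mce}{\mathcal{E}}
\newcommand{\mch}{\mathcal{H}}
\newcommand{\mcn}{\mathcal{N}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\cone}{Cone}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[A Loop Theorem for LCH]{Calabi-Yau Structures and a Loop Theorem for Legendrian Contact Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

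\begin{abstract}
A Legendrian knot that bounds a Lagrangian disk has an augmentation whose linearized contact homology is one-dimensional. We prove a topological converse for fibered knots: if such an augmentation exists, then the closed monodromy extends over a handlebody. The knot is therefore smoothly slice in a homotopy $4$-ball, and in particular topologically slice. The proof uses a weak relative Calabi-Yau structure to build a tower of covers of an $A_\infty$ category that stands in for the exterior of the disk.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context and Goals}

The Legendrian Contact Homology (LCH) of a knot $\Lambda\subset\rr^3$ behaves as though every augmentation came from a surface in the $4$-ball. An exact Lagrangian filling $L$ of Maslov number zero induces an augmentation $\varepsilon$, and the Seidel isomorphism identifies $LCH_*(\varepsilon)$ with $H^{1-*}(L)$ \cite{DR,Ek}. For an arbitrary augmentation, the linearized homology still satisfies the analogue of Poincar\'e-Lefschetz duality \cite{Sa}. Ma and Sabloff \cite{MS} extended this duality to a weak relative Calabi-Yau (CY) structure on the augmentation category; see also \cite{Ch,KL}.

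One would like to know how much topology lies behind the analogy. Ekholm, Honda, and K\'alm\'an asked whether an augmentation with the linearized homology of a surface must come from a filling \cite[Question 8.9]{EHK}. In positive genus the answer is no \cite{Et,GR}. Those examples do not address the disk, where the question has a purely topological consequence: if $LCH_*(\varepsilon)$ is one-dimensional, then $\Lambda$ ought to be slice. The difficulty is that the hypothesis supplies no surface to work with. Our goal is to produce a slice disk from the algebra when the knot is fibered.

\subsection{Results}

All Legendrian knots below have rotation number zero, and all augmentations are $\zz$-graded. Recall that zero surgery on a fibered knot is a surface bundle over the circle. Its monodromy is the \dfn{closed monodromy} of the knot.

\begin{thm}\label{thm:main}
Let $\Lambda$ be a Legendrian knot in the standard contact $\rr^3$ whose knot type $K$ is fibered. Suppose that $\Lambda$ has an augmentation $\varepsilon$ over some field with $\dim LCH_*(\varepsilon)=1$. Then the closed monodromy of $K$ extends over a handlebody.
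\end{thm}

\begin{cor}\label{cor:main}
Such a knot $K$ bounds a smooth disk in a homotopy $4$-ball, and the knot group surjects onto the fundamental group of the exterior of the disk. In particular, $K$ is topologically slice and its Ozsv\'ath-Szab\'o invariant $\tau(K)$ vanishes.
\end{cor}

\begin{rem}
We do not prove that $\Lambda$ bounds a Lagrangian disk or that the homotopy ball is standard, and we do not treat non-fibered knots. The corollary does show that a fibered example that failed to be smoothly slice would disprove the smooth $4$-dimensional Poincar\'e conjecture.
\end{rem}

Here is the idea. The augmentation determines an exceptional object in a category of grid modules. Its orthogonal complement is generated by a finite $A_\infty$ category $\mch$, which we treat as the exterior of the missing disk. The CY structure gives an exact triangle of bimodules
\begin{equation}\label{eq:cy}
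\mch^\vee[-2]\longrightarrow\mch\longrightarrow\mcn\longrightarrow\mch^\vee[-1],
\end{equation}
where $\mcn$ is assembled over a graph in the zero surgery $Y$. The triangle tells us which cohomology classes of $Y$ come from derivations of $\mch$. Such a derivation yields a covering category with the same structure, so the construction can be repeated. In the limit, duality forces the corresponding cover of the fiber to be planar. Homological smoothness of $\mch$ forces enough loops of bounded length to lift to every stage, and these loops determine the handlebody.

The closest earlier result is the loop theorem of Casson and Gordon \cite{CG}, which reaches the conclusion of Theorem~\ref{thm:main} for fibered knots that are already known to be homotopy-ribbon. We follow them in passing from duality to a planar cover and then applying Maskit's theorem \cite{Ma}. Towers of covers go back to Papakyriakopoulos \cite{Pa}, and our solvable covers and localizations are modeled on those of Cochran, Orr, and Teichner \cite{COT}. On the algebraic side, the relation between Hochschild $1$-cocycles and extra gradings is familiar from work of Seidel \cite{Se}, and we use an equivariant form of Shklyarov's pairing \cite{Sh}. The new step is to construct the tower, and to bound the lengths of its relations, without a $4$-manifold. We derive \eqref{eq:cy} directly, so the proof does not depend on \cite{MS}.

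\subsection{Plan of the Paper}

Section~\ref{sec:grid} constructs $\mch$ and the triangle \eqref{eq:cy}, and Section~\ref{sec:surgery} relates them to the zero surgery. Section~\ref{sec:covers} develops covering categories, their derivations, and their duality pairing. We build the tower in Section~\ref{sec:tower} and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:proof}.

\section{Grid Modules and Calabi-Yau Structures}\label{sec:grid}

In this section, we replace the augmentation by a complex of modules over a finite-dimensional algebra and describe its orthogonal complement.

\subsection{Grid Modules}

Fix $n\ge3$, and let $A$ be the algebra of lower triangular matrices of size $n-1$ over a field $k$. A complex of $A$-modules is a diagram $X(1)\to\cdots\to X(n-1)$. Put $X(0)=X(n)=0$, and define the \dfn{microstalks}
\[
\mu_iX=\cone\bigl(X(i-1)\to X(i)\bigr),\qquad i\in\{1,\dots,n\}=\zz/n.
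\]
The dimension of a complex will mean the total dimension of its cohomology. Every object of $D^b(A)$ is a sum of shifted interval modules. An interval module has only scalar endomorphisms, and it is determined by the positions of its two nonzero microstalks, both of dimension one.

Let $\ell_1$ be the constant diagram $k$. For $i>1$, let $\ell_i$ be the simple module at $i-1$, placed in degree $1$. The nonzero microstalks of $\ell_i$ are at $i$ and $i-1$, and
\begin{equation}\label{eq:rep}
\RHom(\ell_i,X)\simeq\mu_iX,\qquad
\RHom(X,\ell_i)\simeq\Hom(\mu_{i-1}X,\mu_{i-1}\ell_i).
\end{equation}
These identifications are induced by $\mu_i$ and $\mu_{i-1}$, respectively. The $\ell_i$ generate $D^b(A)$.

Let $\Gamma$ be the complete bipartite graph on $n$ \dfn{column} vertices and $n$ \dfn{row} vertices, with edges oriented from columns to rows. Its edges are the pairs $e=(i,j)\in(\zz/n)^2$, and its first Betti number is $b=(n-1)^2$. For $X\in D^b(A\otimes A)$, taking a microstalk in one variable gives an object $X_v\in D^b(A)$ for each vertex $v$. Taking microstalks in both variables gives a complex $\mu_eX$ for each edge $e$. The sum of the numbers $\chi(\mu_eX)$ at any vertex telescopes to zero, so
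\[
[X]=\sum_e\chi(\mu_eX)\,e
\]
is a cycle in $\Gamma$.

\begin{prop}\label{prop:grid}
Suppose that $\Lambda$ has an augmentation with one-dimensional linearized homology. Then, for some $n$ and some field $k$ of characteristic zero, there is an object $F\in D^b(A\otimes A)$ such that:
\begin{enumerate}
\item $\RHom(F,F)\simeq k$;
\item $c=[F]$ is a simple cycle whose vertices all have even index, and $\mu_eF$ has dimension one for $e\in c$ and zero otherwise;
\item the edges of $c$ are the corners of a grid diagram of $K$ or its mirror.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[\S5 and \S7]{NRSSZ}, we have $H^*\Hom_+(\varepsilon,\varepsilon)\cong LCH_{1-*}(\varepsilon)$, and the positive augmentation category is equivalent to the category of compactly supported complexes of sheaves on $\rr^2$ that are microsupported on $\Lambda$ with microlocal rank one. Thus there is such a sheaf whose endomorphism complex is one-dimensional.

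Deform the front into a curve made of segments of slope $\pm1$, and rotate it to a grid diagram that uses only even-numbered lines. By the grid description in \cite[\S3]{STZ}, taking stalks on the squares embeds the sheaf category fully faithfully in the derived category of bigraded $k[x,y]$-modules. Our sheaf vanishes outside the grid, so it gives $F\in D^b(A\otimes A)$. The complex $\mu_eF$ is the total complex of the four stalks around the lattice point $e$. The microsupport conditions make it acyclic except at the corners of the diagram, where it has dimension one.

If the field has characteristic $p$, represent $F$ by a bounded complex of projective modules and lift the modules to a Cohen ring $O$. The obstruction to lifting the differential from $O/p^j$ to $O/p^{j+1}$ lies in $\operatorname{Ext}^2(F,F)=0$, so $F$ lifts to $O$. A perfect complex over $O$ whose reduction has dimension at most one is zero or a shift of $O$. Hence (1) and (2) persist over the fraction field of $O$.
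\end{proof}

\subsection{The Orthogonal Category}

Let $\mce\subset D^b(A\otimes A)$ consist of the objects $X$ with $\RHom(F,X)=0$. The ambient category is smooth and has a full exceptional collection of length $b$. Smoothness passes to semiorthogonal components \cite{LS}, and $K_0$ and Hochschild homology are additive for semiorthogonal decompositions. Therefore $\mce$ is smooth, and
\begin{equation}\label{eq:rank}
\operatorname{rank}K_0(\mce)=\dim\HH_0(\mce)=b-1.
\end{equation}

For an edge $f=(i,j)$, put $\ell_f=\ell_i\otimes\ell_j$ and $f^-=(i-1,j-1)$. The cycle $z_f=[\ell_f]$ has length four, and it has coefficient $1$ on both $f$ and $f^-$. Define
\[
L_f=\cone\bigl(\RHom(F,\ell_f)\otimes F\to\ell_f\bigr),\qquad c_f=[L_f].
\]
The objects $L_f$ generate $\mce$, and $\RHom(L_f,X)\simeq\mu_fX$ for $X\in\mce$.

\begin{lem}\label{lem:cycles}
We have $c_f=z_f-c(f^-)\,c$, where $c(f^-)$ is the coefficient of $f^-$ in $c$. This is a simple cycle through $f$. The complex $\RHom(L_e,L_f)$ has dimension one if $e\in c_f$ and zero otherwise.
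\end{lem}

\begin{proof}
If $f^-\notin c$, then $L_f=\ell_f$ by \eqref{eq:rep}. Otherwise, \eqref{eq:rep} shows that $L_f$ is the cone of a map from a shift of $F$ to $\ell_f$ that is an isomorphism on $\mu_{f^-}$. Since the vertices of $c$ have even index, $c$ meets $z_f$ exactly in the closed edge $f^-$. The claims follow.
\end{proof}

Let $\mch$ be a strictly unital minimal $A_\infty$ model for the full subcategory on the $L_f$. We name its objects by the edges of $\Gamma$. For $e\in c_f$, choose a generator $x_{ef}$ of $\mch(e,f)$, with $x_{ff}$ the unit.

\subsection{The Calabi-Yau Triangle}

We also write $\mch$ for the diagonal bimodule, and we put $\mch^\vee(f,f')=\mch(f',f)^*$. Let $\mch_v$ be the full subcategory on the edges at a vertex $v$, and let $f|_v$ be the restriction of the module $\mch(-,f)$ to $\mch_v$. Define bimodules
\[
\mcn_v(f,f')=\hom_{\mch_v}(f|_v,f'|_v),\qquad
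\mcn_e(f,f')=\Hom\bigl(\mch(e,f),\mch(e,f')\bigr).
\]
Let $\mcn$ be the fiber of the map $\bigoplus_v\mcn_v\to\bigoplus_e\mcn_e$ that takes the difference of the restrictions from the two ends of each edge. The Yoneda functor gives a morphism $\mch\to\mcn$.

\begin{prop}\label{prop:cy}
Each $\mch_v$ is Morita equivalent to $A$, and $H^0\mcn_v(f,f)=k$ for $v\in c_f$. The morphism $\mch\to\mcn$ fits into an exact triangle \eqref{eq:cy}.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:cycles}, $(L_f)_v$ is a shifted interval module for $v\in c_f$. As $e$ runs over the edges at $v$, the objects $(L_e)_v$ are the generators $\ell_j$ of $D^b(A)$. For $X\in\mce$, the map $\RHom(L_e,X)\to\RHom((L_e)_v,X_v)$ is a quasi-isomorphism, since both sides are identified with $\mu_eX$. Thus $\mch_v$ is Morita equivalent to $A$, and $f|_v$ corresponds to $(L_f)_v$, compatibly with microstalks. This proves the first sentence.

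Let $B=k^{n-1}\times M_{n-1}(k)$, and embed $A$ in $B$ by $a\mapsto(\operatorname{diag}a,a)$. Under the Morita equivalence of $B$ with $k^n$, the functor $B\otimes^L_A-$ is $(\mu_1,\dots,\mu_{n-1},\mu_n[-1])$. The trace $(d,m)\mapsto\operatorname{tr}m-\sum_id_i$ on $B$ is nondegenerate and vanishes on $A$. Since $\dim B=2\dim A$, it identifies the bimodule $B/A$ with $A^*$. (This is the weak form of the relative CY structure in type $A$ from \cite{BD}.) Taking the tensor square of $A\to B$ gives an exact sequence
\[
0\to A\otimes A\to(B\otimes A)\oplus(A\otimes B)\to B\otimes B\to A^*\otimes A^*\to0.
\]
Apply $\Hom_{A\otimes A}(X,-\otimes_{A\otimes A}X')$, where $X$ and $X'$ are bounded complexes of finitely generated projective modules. We obtain a natural exact sequence of complexes
\begin{multline*}
0\to\Hom(X,X')\to\bigoplus_v\Hom(X_v,X'_v)\\
\to\bigoplus_e\Hom(\mu_eX,\mu_eX')\to\Hom(X',X)^*\to0.
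\end{multline*}
Restricting to the objects $L_f$ gives \eqref{eq:cy}.
\end{proof}

\section{The Zero Surgery}\label{sec:surgery}

We next give the cycles $c_f$ a topological meaning. Theorem~\ref{thm:main} is insensitive to mirroring, so we do not distinguish $K$ from its mirror. Let $Y$ be the zero surgery on $K$, and let $G=\pi_1(Y)$.

\begin{lem}\label{lem:surgery}
There are an embedding $\Gamma\subset Y$ and an isotopy from $\Gamma$ to a disjoint graph $\Gamma'$ with the following properties.
\begin{enumerate}
\item $G$ is the quotient of $\pi_1(\Gamma)$ by the normal closure of the loops $c_f$.
\item In any regular cover of $Y$, write $c_f$ for the lifted loop through a lifted edge $f$. The loops $c_f$ bound an equivariant family of $2$-chains $\Delta_f$ with the following property: if $y$ is a cycle in the preimage of $\Gamma$ and $y'$ is its image under the lifted isotopy, then $\Delta_f\cdot y'$ is the coefficient of $f$ in $y$.
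\end{enumerate}
\end{lem}

\begin{proof}
Regard $S^3$ as the join of two copies of $\rr/n\zz$. Each point of the middle torus $(\rr/n\zz)^2$ lies on one segment of the join. The segments through $(\zz/n)^2+(s,s)$ form a graph $\Gamma_s$, and these graphs are disjoint for distinct values of $s$ modulo $1$. Take $\Gamma=\Gamma_0$ and $\Gamma'=\Gamma_{-1/2}$, with the isotopy $\Gamma_s$ for $-1/2\le s\le0$. The cycle $c\subset\Gamma$ is the knot of the grid diagram, with its vertical and horizontal segments pushed into opposite solid tori. Realize $K$ as the translate of $c$ in $\Gamma_\delta$, for a small $\delta>0$.

Let $\Box_f$ be the unit square in the torus with opposite corners $f$ and $f^-$. Sliding its sides toward the two circles gives a homotopy from $\partial\Box_f$ to $z_f$ that fixes the corners and misses $\Gamma_s$ for $s\notin\zz$. The complement of $\Gamma_\delta$ deformation retracts to $\Gamma$, and $z_f$ is a meridian of the edge of $\Gamma_\delta$ through $\Box_f$. That edge belongs to $K$ exactly when $f^-\in c$. Hence $\pi_1(S^3\setminus K)$ is obtained from $\pi_1(\Gamma)$ by killing the loops $c_f=z_f$ with $f^-\notin c$.

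Now suppose that $f^-\in c$. Base loops at the corner $f$, and work in the complement of $K\cup\Gamma'$. Then $z_f=m'\cdot\gamma m\gamma^{-1}$. Here $m'$ runs along the diagonal of $\Box_f$ and around its center, $\gamma$ runs along two sides to $f^-$, and $m$ is a small meridian of $K$. By Lemma~\ref{lem:cycles},
\begin{equation}\label{eq:lasso}
c_f=m'\cdot\gamma\,\bigl(m\,c^{-c(f^-)}\bigr)\,\gamma^{-1}.
\end{equation}
The loop in parentheses lies in a tubular neighborhood of $K$ that misses $\Gamma'$. The linking number of $m$ with $K$ is a fixed sign times $c(f^-)$, so all of these loops represent the same integral slope. Surgery along this slope, in a very thin neighborhood of $K$, has the fundamental group described in (1). By \eqref{eq:rank}, the $c_f$ span a subgroup of $H_1(\Gamma)$ of rank at most $b-1$. The surgery therefore has positive first Betti number, and the slope is zero. This proves (1).

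For every $f$, the loop $c_f$ is now homotopic to $m'$ in $Y\setminus\Gamma'$, by \eqref{eq:lasso} or by the equality $c_f=z_f$. Thus it bounds a singular disk that meets $\Gamma'$ once, at the center of $\Box_f$. The sign is independent of $f$, and we orient $Y$ to make it positive. The diagonal from $f$ to the center is the track of the isotopy, so the lifts of these disks satisfy (2).
\end{proof}

\section{Covering Categories}\label{sec:covers}

This section sets up the categories that make up the tower and proves the facts that we need about each of them. All bar constructions and Hochschild complexes are normalized. The \dfn{arity} of a multilinear map is its number of inputs.

\subsection{Models}

Let $\kk\supset k$ be a field with an automorphism $\sigma$ that fixes $k$. The group $G$ acts on $\kk$ through its abelianization $\zz$. Let $N\subset G$ be a normal subgroup that acts trivially on $\kk$, and let $\Gamma_N\subset Y_N$ be the corresponding covers. Put $\pi=G/N$, and let $R=\kk*\pi$ be the skew group ring. An $R$-module is a $\kk$-vector space with a semilinear action of $\pi$.

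We consider strictly unital minimal $A_\infty$ categories over $\kk$ whose objects are the edges of $\Gamma_N$, and whose morphisms have one basis element $x_{ef}$ for each pair with $e\in c_f$, graded as before. The operations $m^r$ must be equivariant for the semilinear action of $\pi$ that permutes this basis.

For $e\in c_f$, let $\gamma_{ef}$ be the embedded, positively oriented path in $c_f$ from the column vertex of $e$ to the column vertex of $f$. A matrix coefficient with inputs $x_{e_0e_1},\dots,x_{e_{r-1}e_r}$ and output $x_{e_0e_r}$ has an associated loop
\[
\gamma_{e_0e_1}\cdots\gamma_{e_{r-1}e_r}\gamma_{e_0e_r}^{-1}.
\]
The loops of the nonzero coefficients of $m^r$ are the \dfn{relators} of arity $r$.

\begin{defn}
A \dfn{model} is a category of this form that is obtained from the category of Section~\ref{sec:grid} by finitely many of the following operations:
\begin{itemize}
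\item extension of scalars from $k$ to $\kk$;
\item a \dfn{gauge transformation}, that is, an equivariant strictly unital $A_\infty$ isomorphism whose linear part is the identity;
\item passage to a \dfn{cover}: if $N'\subset N$ is normal in $G$ and contains all relators, lift the operations to $\Gamma_{N'}$, keeping their coefficients.
\end{itemize}
\end{defn}

In the last operation, the condition on relators guarantees that the output of each lifted product exists, and the $A_\infty$ relations lift term by term.

From now on $\mch$ denotes an arbitrary model. Define $\mch_v$, $\mcn_v$, $\mcn_e$, and $\mcn$ as before. Let $\mcb$ be the bar resolution of the diagonal bimodule, and let $\mcb_a\subset\mcb$ be spanned by the words with at most $a$ interior letters.

\begin{prop}\label{prop:models}
There is a function $\beta$, with $\beta(a)\ge a$, such that every model has the following properties.
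\begin{enumerate}
\item $\mch_v$ is Morita equivalent to $A\otimes\kk$, and $H^0\mcn_v(f,f)=\kk$ for $v\in c_f$.
\item There is an equivariant exact triangle \eqref{eq:cy}.
\item For all $a\ge1$, the projection $\mcb/\mcb_a\to\mcb/\mcb_{\beta(a)}$ is equivariantly null-homotopic.
\end{enumerate}
\end{prop}

\begin{proof}
For the original category, (1) and (2) are Proposition~\ref{prop:cy}. By smoothness, $\mcb/\mcb_a$ is a compact bimodule. Since the colimit of the bimodules $\mcb/\mcb_{a'}$ is zero, (3) holds for some $\beta$. Extension of scalars preserves all three properties. So does a gauge transformation, which induces a filtered isomorphism of bar resolutions.

It remains to treat a cover. The categories $\mch_v$ and the modules $f|_v$ are unchanged, which gives (1). Each basis element of $\mch$, $\mch^\vee$, or $\mcb$ carries a path between its two objects, made of paths $\gamma_{ef}^{\pm1}$. Each nonzero space $\mcn_v(f,f')$ or $\mcn_e(f,f')$ carries the path that follows $c_f$ to $v$ or $e$ and then follows $c_{f'}$. All structure maps preserve these paths modulo $N'$, and the corresponding bimodules on the cover are obtained by lifting the paths. A pre-morphism between two of these bimodules therefore induces one on the cover: keep only the coefficients that preserve paths modulo $N'$. This operation commutes with the differential, which gives (3).

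Apply the same operation to a quasi-isomorphism from $\mch^\vee[-2]$ to the fiber of $\mch\to\mcn$. The result is a morphism $\theta$ on the cover. Its linear part at a pair $(f,f)$ is unchanged, because all paths there are trivial. On cohomology, every nonzero sub-bimodule of $\mch^\vee$ contains the dual of some unit, so $\theta$ is injective on cohomology. With the first object fixed, the source and target have the same finite total dimension, as they did before lifting. Hence $\theta$ is a quasi-isomorphism.
\end{proof}

Property (3) has two consequences. First, the diagonal is a homotopy retract of $\mcb_{\beta(1)}$, so it is compact as an equivariant bimodule. Second, maps out of $\mcb/\mcb_a$ compute the complex of Hochschild cochains of arities greater than $a$. We obtain the following, with or without equivariance.

\begin{cor}\label{cor:short}
A Hochschild cocycle supported in arities greater than $\beta(a)$ is the coboundary of a cochain supported in arities greater than $a$.
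\end{cor}

\subsection{Derivations}

Let $C$ be the Hochschild chain complex of a model. It is a semifree complex of $R$-modules, and it is perfect because the diagonal is compact. Let $u_f\in H_0(C)$ be the class of the unit of $f$.

The action map
\begin{equation}\label{eq:ev}
\mcn_e=\mch^\vee(-,e)\otimes\mch(e,-)\longrightarrow\mch^\vee
\end{equation}
takes the identity cocycle of $\mcn_e$ to a chain map $\partial_e:C\to\kk$, the supertrace of the module $\mch(e,-)$. Write $\kk\Gamma_N$ for the free $R$-module spanned by the edges, and set $\partial=\sum_e\partial_e\cdot e:C\to\kk\Gamma_N$. Then $\partial u_f=c_f$. Put
\[
Z=H_1(\Gamma_N;\kk),\qquad U=\operatorname{span}\{c_f\},\qquad P=\partial H_0(C).
\]
By Lemma~\ref{lem:surgery}, $Z/U=H_1(Y_N;\kk)$.

Let $I$ be an $R$-module, and let $w:\kk\Gamma_N\to I$ be an $R$-linear map that vanishes on $U$. A \dfn{derivation with weights $w$} is an equivariant Hochschild $1$-cocycle $D$, with coefficients in $\mch\otimes_\kk I$, whose linear part is
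\[
D^1(x_{ef})=x_{ef}\otimes w(\gamma_{ef}).
\]
A $1$-cochain has no component of arity zero, since $\mch(f,f)$ lies in degree zero.

\begin{lem}\label{lem:deriv}
We have $U\subset P\subset Z$. A derivation with weights $w$ exists if and only if $w\circ\partial:C\to I$ is null-homotopic. The same holds for $I=\kk$ with all equivariance conditions omitted.
\end{lem}

\begin{proof}
By adjunction, $\HH^*(\mch,\mcn_v)=\HH^*(\mch_v)=\kk$ and $\HH^*(\mch,\mcn_e)=\kk$. Each is generated by the identity. Hence Hochschild cochains with coefficients in $\mcn$ compute the cellular cohomology of the graph. The triangle \eqref{eq:cy} gives an exact sequence
\begin{equation}\label{eq:les}
\HH^1_\pi(\mch,\mch\otimes I)\xrightarrow{\ \rho\ }H^1(\Gamma;I)\xrightarrow{\ o\ }H^0\Hom_R(C,I),
\end{equation}
and a similar sequence without equivariance.

We first identify $o$. Morphisms $\mcn_e\to\mch^\vee$ are dual to $\HH_*(\mch,\mcn_e)=\mch(e,e)^*$. So the morphism supplied by the triangle is a scalar $s_e$ times \eqref{eq:ev}. The cohomology of $\mcn(f,f)$ is that of the circle $c_f$, and the identity of $\mcn_f(f,f)$ represents its generator in degree one. Thus $s_f\ne0$. In the non-equivariant sequence, the coboundary of a vertex $v$ maps to zero. Evaluating on $u_f$, for an edge $f$ at $v$, gives $s_f=s_{f'}$, where $f'$ is the other edge of $c_f$ at $v$. The edge $f'$ is the cyclic predecessor of $f$ at $v$, so all the $s_e$ are equal. After rescaling, $o(w)=w\circ\partial$. Since coboundaries map to zero, $P\subset Z$.

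Next, let $D$ be a $1$-cocycle with $\rho(D)=[w']$. Then the image of $D$ in each $\mcn_v\otimes I$ is the coboundary of a cochain $\alpha_v$. These can be chosen so that, along each edge $e$, the row primitive and the column primitive differ by $w'(e)$ up to a coboundary. For $v\in c_f$, the arity zero part of $\alpha_v$ at $f$ is closed. By Proposition~\ref{prop:models}(1), it defines an element $\alpha_v(f)\in I$. As $v$ moves along $c_f$, this element changes by $w'$. In particular, $w'(c_f)=0$.

Let $v$ be the column vertex of an edge $e\in c_f$. The morphism $x_{ef}$ is nonzero in the cohomology of $\mcn_v(e,f)$, since it acts nontrivially on $\mch(e,e)$. So the coboundary equation in arity one says that $D^1$ multiplies $x_{ef}$ by
\[
\alpha_v(e)-\alpha_v(f)=w'(\gamma_{ef})+\kappa(e)-\kappa(f),
\]
where $\kappa(f)$ is the value of $\alpha_\bullet(f)$ at the column vertex of $f$. Here we have absorbed an overall sign into $\rho$. Subtracting the coboundary of the $0$-cochain $\pm\kappa$ gives a derivation with weights $w'$. By \eqref{eq:les}, this proves existence when $o(w)=0$.

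Conversely, suppose that $D$ has weights $w$. Then $(w-w')(\gamma_{ef})=\kappa(e)-\kappa(f)$. Taking $e$ and $f$ consecutive at a column shows that $\kappa(e)$ depends only on the column of $e$. Taking them consecutive at a row shows that $(w-w')(e)-\kappa(e)$ depends only on the row of $e$. So $w-w'$ is a coboundary, and $o(w)=o(w')=0$.
\end{proof}

\begin{lem}\label{lem:short}
The space $P$ lies in the span of $U$ and the relators of arity at most $\beta(1)$.
\end{lem}

\begin{proof}
Let $w:\kk\Gamma_N\to\kk$ be a linear map that vanishes on this span, and define $D^1$ from $w$ as above. The cocycle $[m,D^1]$ is obtained by multiplying each coefficient of $m$ by the value of $w$ on its loop. It is therefore supported in arities greater than $\beta(1)$. By Corollary~\ref{cor:short}, it equals $[m,\phi]$ for some $\phi$ supported in arities at least two. Then $D^1-\phi$ is a derivation with weights $w$, and Lemma~\ref{lem:deriv} shows that $w(P)=0$.
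\end{proof}

\subsection{The Duality Pairing}

Identify $C^\#=\Hom_R(C,R)$ with the complex of $\kk$-linear functionals on $C$ that vanish on almost all $\pi$-translates of any given chain. It carries a natural semilinear action of $\pi$.

\begin{lem}\label{lem:pairing}
There is an isomorphism $\Theta:C\to C^\#$ in the derived category of $R$-modules with $\Theta(u_e)=[\partial_e]$ for every edge $e$.
\end{lem}

\begin{proof}
For a bimodule $M$, not assumed equivariant, set
\[
T(M)=\RHom_\pi\Bigl(\mch,\ \bigoplus_{h\in\pi}h_*(\mch^\vee\otimes_\mch M)\Bigr),
\]
where the morphisms are those of equivariant bimodules. Since the diagonal is compact, $T$ commutes with direct sums. For a free bimodule $M_{ef}=\mch(-,e)\otimes\mch(f,-)$, the sum over $\pi$ is locally finite and hence is also a product. Adjunction and the Yoneda lemma give
\[
T(M_{ef})\simeq\RHom_\mch\bigl(\mch(e,-),\mch(f,-)\bigr)\simeq\mch(f,e).
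\]
The right side is also the Hochschild chain complex of $M_{ef}$. These identifications are natural in $e$ and $f$ and compatible with $\pi$. As the free bimodules generate, $T$ is naturally equivalent to the Hochschild chain functor.

We have $T(\mch)\simeq C^\#$, and this defines $\Theta$. Finally, apply naturality to the multiplication map $M_{ee}\to\mch$. On Hochschild chains it takes the unit to $u_e$. After tensoring with $\mch^\vee$ it becomes \eqref{eq:ev}, which takes the identity to $\partial_e$.
\end{proof}

\section{The Tower}\label{sec:tower}

We now use derivations to produce covers. From here on $K$ is fibered of genus $g$. Let $S\subset Y$ be the closed fiber, so that $N_0=\pi_1(S)$ is the commutator subgroup of $G$.

\subsection{A Normal Form}

The next lemma is a version of the Poincar\'e-Dulac normal form.

\begin{lem}\label{lem:normal}
Suppose that a model has a derivation with weights $w:\kk\Gamma_N\to I$. Suppose also that, for each nonzero $\omega\in I$, there is a $\kk$-linear map $\lambda_\omega:I\to\kk$ with $\lambda_\omega(\omega)=1$ that commutes with the stabilizer of $\omega$ in $\pi$. Then, after a gauge transformation, $w$ vanishes on every relator.
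\end{lem}

\begin{proof}
By choosing orbit representatives, we may assume that $\lambda_{h\omega}=h\lambda_\omega h^{-1}$. Define the weight of a matrix coefficient to be the value of $w$ on its loop, and denote the part of a cochain of weight $\omega$ by a subscript. Weights add under the Gerstenhaber bracket, and $[m_\omega,D^1]=m_\omega\otimes\omega$. In particular, $m^2$ has weight zero.

Suppose that $r\ge3$ and that $m^s$ has weight zero for $s<r$. For $\omega\ne0$, the cochain $D_\omega$ is supported in arities at least two. The weight $\omega$ part of $[m,D]=0$ therefore gives
\[
[m,D_\omega]+m^r_\omega\otimes\omega\equiv0
\]
modulo arities greater than $r$. The equivariant cochain $\phi=\sum_{\omega\ne0}\lambda_\omega(D_\omega)$ then satisfies $[m,\phi]\equiv-\sum_{\omega\ne0}m^r_\omega$. Regard $\phi$ as a coderivation of the bar coalgebra. We have $e^{-\phi}me^{\phi}\equiv m+[m,\phi]$, since the iterated brackets lie in arities greater than $r$. This gauge transformation leaves the lower operations alone and makes $m^r$ have weight zero. It carries $D$ to another derivation with weights $w$, so we can continue.

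To make the process converge, note that $[m,\phi]$ is supported in arities at least $r$. If $r>\beta(a)$, Corollary~\ref{cor:short} lets us replace $\phi$ by a cochain with the same coboundary that is supported in arities greater than $a$. Taking $a$ as large as possible at each step, we find that each component of the composite gauge transformation stabilizes.
\end{proof}

\subsection{The Infinite Cyclic Cover}

Begin with the original category over $k$. Since $H_1(Y)=\zz$, the cycles $c_f$ span a space of dimension $b-1$. By \eqref{eq:rank}, the $u_f$ span $H_0(C)$, so $P=U$. Lemmas~\ref{lem:deriv} and~\ref{lem:normal} therefore apply with $I=k$ and with $w$ a cocycle representing $G\to\zz$. After a gauge transformation all relators lie in $N_0$, and we obtain a model on $\Gamma_{N_0}$.

\begin{lem}\label{lem:half}
For this model, $H_0(C)$ has rank $b-1$ over $k[t^{\pm1}]$, and $P/U$ is a $g$-dimensional subspace of $Z/U=H_1(S;k)$.
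\end{lem}

\begin{proof}
The complex $C/(t-1)C$ is a direct summand of the Hochschild complex on $\Gamma$, spanned by the cyclic words whose loops lift to the cover. So $H_0(C)$ has rank at most $b-1$. The module $Z$ is free of rank $-\chi(\Gamma)=b-1$, and $Z/U$ is torsion. Let $M$ be $H_0(C)$ modulo torsion. It follows that $M$ has rank $b-1$ and that $\partial:M\to Z$ is injective.

Since $k[t^{\pm1}]$ is a principal ideal domain, Lemma~\ref{lem:pairing} identifies $M$ with its dual $M^\#$. The module $Z$ is a direct summand of $k\Gamma_{N_0}$, so $Z^\#$ is generated by the coordinate functionals. The transpose $Z^\#\to M^\#\cong M$ of $\partial$ sends these to the classes $u_e$. Its cokernel is thus isomorphic to $P/U$. A square matrix and its transpose have cokernels of equal dimension, so $\dim P/U=\dim Z/P$. These dimensions add up to $2g$.
\end{proof}

\subsection{Higher Covers}

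In higher covers, a weight may have an infinite cyclic stabilizer. We enlarge the field in order to deal with this. Choose $(\kk,\sigma)$ so that every nonzero operator $\sum_ia_i\sigma^i$, with $a_i\in\kk$, is surjective on $\kk$. Such a field exists. An equation $\sum_{i=0}^da_i\sigma^i(y)=a$ with $a_0a_d\ne0$ is solved by adjoining $d$ independent variables $y,\dots,\sigma^{d-1}(y)$, and $\sigma$ extends to an automorphism of the new field. Do this for all equations, and repeat countably many times.

Let $\mch_0$ be the model of Lemma~\ref{lem:half} with scalars extended to $\kk$. Note that $N_0$ acts trivially on $\kk$.

Call a group \dfn{PTFA} if it has a finite normal series with torsion-free abelian quotients. We use two standard facts about a PTFA group $Q$; see \cite[\S2]{COT} and \cite{St}. First, $\kk Q$ is an Ore domain, and hence so is any skew Laurent extension of it. Second, a map of free $\kk Q$-modules is injective if it becomes injective after applying $\kk\otimes_{\kk Q}-$.

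\begin{prop}\label{prop:tower}
There are normal subgroups $N_0\supset N_1\supset\cdots$ of $G$ and models $\mch_j$ on $\Gamma_{N_j}$ with the following properties. Write $Q_j=N_0/N_j$, and use the subscript $j$ for the objects attached to $\mch_j$.
\begin{enumerate}
\item $Q_j$ is PTFA.
\item An element $\gamma\in N_j$ lies in $N_{j+1}$ if and only if $q[\gamma]\in P_j/U_j$ for some nonzero $q\in\kk Q_j$.
\item $\mch_j$ is a cover of a model on $\Gamma_{N_0}$ that is gauge equivalent to $\mch_0$.
\item The quotient of $H_0(C_j)$ by the span of the $u_f$ is $R_j$-torsion.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $N_j$ and $\mch_j$ have been constructed. Let $R'$ be the Ore localization of $R_j$ at the nonzero elements of $\kk Q_j$. Embed $R'\otimes_{R_j}(Z_j/P_j)$ in an injective $R'$-module $I$. Localization is flat, so $I$ is also injective over $R_j$. Extend the map $Z_j\to I$ to a map $w:\kk\Gamma_{N_j}\to I$. The composite $w\circ\partial$ vanishes on homology, so it is null-homotopic by injectivity. Lemma~\ref{lem:deriv} gives a derivation with weights $w$.

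We check the remaining hypothesis of Lemma~\ref{lem:normal}. For $1\ne q\in Q_j$, the element $q-1$ is invertible in $R'$. So the stabilizer of a nonzero $\omega\in I$ meets $Q_j$ trivially. If the stabilizer is trivial, any functional with $\lambda_\omega(\omega)=1$ will do. Otherwise, it is generated by an element $h$ that acts on $\kk$ as $\sigma^d$ with $d\ne0$. By our choice of field, $\kk$ is a divisible module over the principal ideal domain $\kk*\langle h\rangle$, and so it is injective. The isomorphism $\kk\omega\to\kk$ therefore extends to the required map $\lambda_\omega$.

After a gauge transformation, all relators of $\mch_j$ lie in the kernel $N_{j+1}$ of $w:N_j\to I$. This subgroup is normal in $G$ and satisfies (2). The group $N_j/N_{j+1}$ embeds in $I$, which gives (1). Let $\mch_{j+1}$ be the cover. Since $Q_j$ acts trivially on $\kk$, the coefficients of the gauge transformation are invariant under $Q_j$. It therefore descends to $\Gamma_{N_0}$, which gives (3).

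By (3), $\kk\otimes_{\kk Q_j}C_j$ is a direct summand of a complex isomorphic to $C_0$. Its zeroth homology thus has rank at most $b-1$ over $R_0$. Replace $C_j$ by a bounded below complex of finitely generated free modules. By the second fact about PTFA groups, the rank of each differential is at least the rank of its reduction to $R_0$. Hence $H_0(C_j)$ has rank at most $b-1$. On the other hand, $Z_j$ has rank $b-1$. The quotient $Z_j/U_j$ is the first homology of a cover of $S$, so it has finite rank over $\kk Q_j$ and is $R_j$-torsion. Since $\partial u_f=c_f$, the $u_f$ span a submodule of rank $b-1$. This proves (4).
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Put $N_\infty=\bigcap_jN_j$. For $j\le\infty$, let $S_j\to S$ be the cover corresponding to $N_j$, so that $Y_{N_j}=S_j\times\rr$. We show that $S_\infty$ is planar and that $N_\infty$ spans at least half of the homology of $S$. These two facts yield the handlebody.

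\subsection{Planarity}

\begin{lem}\label{lem:isotropic}
Any two closed curves in $S_j$ that represent elements of $N_{j+1}$ have algebraic intersection number zero.
\end{lem}

\begin{proof}
We drop the subscript $j$ from $C$, $P$, $U$, $R$, and $\pi$. First let $x=\partial\xi$ and $y=\partial\eta$ be elements of $P$. Define
\[
\langle\xi,\eta\rangle=\sum_{h\in\pi}\Theta(\xi)(h\eta)\,h\in R,\qquad
\langle E,y'\rangle=\sum_{h\in\pi}(E\cdot hy')\,h,
\]
where $E$ is a $2$-chain in $S_j\times\rr$. Both expressions are $R$-linear in the first variable. Lemmas~\ref{lem:surgery} and~\ref{lem:pairing} give $\langle\Delta_f,y'\rangle=\langle u_f,\eta\rangle$.

By Proposition~\ref{prop:tower}(4), we can write $p\xi=\sum_fp_fu_f$, a finite sum with $p,p_f\in R$ and $p\ne0$. The chain $E=\sum_fp_f\Delta_f$ has boundary $px$, and
\[
\langle E,y'\rangle=p\,\langle\xi,\eta\rangle.
\]
Sweeping $x$ toward the two ends of $\rr$ gives locally finite chains $E_+$ and $E_-$, each with boundary $x$. The sum $\langle E_\pm,y'\rangle$ lies in a ring of skew Laurent series over $\kk Q_j$, which has no zero divisors. The locally finite cycle $pE_\pm-E$ is supported over a half-line. Sweeping it to infinity shows that it is a locally finite boundary, so it has intersection number zero with every compact cycle. Hence $p\langle E_\pm,y'\rangle=p\langle\xi,\eta\rangle$, and cancelling $p$ gives
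\[
\langle E_+,y'\rangle=\langle\xi,\eta\rangle=\langle E_-,y'\rangle.
\]
In particular, $(E_+-E_-)\cdot y'=0$. Up to sign, this is the intersection number of the classes of $x$ and $y$ in $H_1(S_j;\kk)$.

Since $P$ is invariant under $Q_j$, the sesquilinear form $\sum_{q\in Q_j}(x\cdot qy)\,q$ vanishes on $P/U$. Since $\kk Q_j$ is a domain, it also vanishes on all classes that some nonzero element of $\kk Q_j$ carries into $P/U$. The lemma now follows from Proposition~\ref{prop:tower}(2).
\end{proof}

\begin{prop}\label{prop:planar}
The surface $S_\infty$ is planar.
\end{prop}

\begin{proof}
Otherwise, $S_\infty$ contains two closed curves that meet once, transversely. Only finitely many deck transformations move their union so that it meets itself. The union therefore embeds in $S_j$ for large $j$. The images represent elements of $N_\infty\subset N_{j+1}$ and meet once, contradicting Lemma~\ref{lem:isotropic}.
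\end{proof}

\subsection{Loops of Bounded Length}

Planarity alone would allow $N_\infty$ to be trivial. The uniform bound in Lemma~\ref{lem:short} rules this out when $g>0$.

\begin{prop}\label{prop:betti}
The group $\pi_1(S)/N_\infty$ has first Betti number at most $g$.
\end{prop}

\begin{proof}
Up to translation, only finitely many loops in $\Gamma_{N_0}$ can occur as relators of arity at most $\beta(1)$. Choose $j$ so large that any of these loops that lies in $N_j$ also lies in $N_\infty$. By Proposition~\ref{prop:tower}(3), $\mch_0$ is gauge equivalent to a model whose relators all lie in $N_j$. A gauge transformation preserves the representable modules and their traces, so this model has the same space $P_0$. By Lemma~\ref{lem:short}, $P_0/U_0$ lies in the span of $N_\infty$ in $H_1(S;\kk)$. By Lemma~\ref{lem:half}, this span has dimension at least $g$.
\end{proof}

\subsection{The Handlebody and the Disk}

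Maskit's planarity theorem \cite{Ma} states that if a regular cover of a closed oriented surface is planar, then its defining subgroup is normally generated by positive powers of finitely many disjoint simple closed curves.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:planar}, Maskit's theorem applies to $N_\infty$. The group $\pi_1(S)/N_\infty$ embeds in the product of the torsion-free groups $Q_j$, so the simple curves themselves lie in $N_\infty$. Attach $2$-handles to $S\times[0,1]$ along these curves in $S\times\{1\}$. The resulting $3$-manifold has fundamental group $\pi_1(S)/N_\infty$. Its first Betti number is $g+g'$, where $g'$ is the total genus of the new boundary components. Proposition~\ref{prop:betti} gives $g'=0$. Capping off these spheres produces a handlebody $V$ with $\partial V=S$ and
\[
\ker\bigl(\pi_1(S)\to\pi_1(V)\bigr)=N_\infty.
\]
The monodromy preserves $N_\infty$, since $N_\infty$ is normal in $G$. By Dehn's lemma, it takes a complete system of meridians of $V$ to another such system, and so it extends over $V$.
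\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We follow \cite{CG}. Let $W$ be the mapping torus of the extension. Then $\partial W=Y$, $\chi(W)=0$, and $\pi_1(W)=G/N_\infty$. Attach a $2$-handle along a meridian of $K$ so as to undo the surgery. The result has boundary $S^3$ and Euler characteristic $1$. It is simply connected because the meridian normally generates $G$, so it is a homotopy $4$-ball. The cocore of the handle is a disk with boundary $K$ and exterior $W$.

A homotopy $4$-ball with boundary $S^3$ is homeomorphic to $B^4$ \cite{Fr}, so $K$ is topologically slice. Finally, $\tau$ vanishes on knots that bound smooth disks in homology $4$-balls \cite[Theorem 1.1]{OS}.
\end{proof}

\end{document}
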